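\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\GR}{GR}
\numberwithin{equation}{section}

\title[Bicliques in algebraic graphs]{Bicliques in algebraic graphs over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
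We decide when the K\H{o}v\'ari--S\'os--Tur\'an bound for $K_{s,s}$-free graphs can be attained by a hypersurface of bounded degree over a finite field of large characteristic. This happens {\em only for $s=2$ and $s=3$}. We further show that a hypersurface attaining the bound for $K_{s,t}$-free graphs can exist only if $t$ is {\em exponentially large} in $s$, as it is in the construction of Bukh. The equations may depend on the field in an arbitrary way.

The proofs treat the hypersurface as the {\em manifold of solutions} of a system of second order differential equations, and use the canonical projective structures on the leaves of its two foliations.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Overview of the Zarankiewicz problem}
This paper applies the local geometry of differential equations to a question in extremal graph theory. Let $\ex(n,K_{s,t})$, $2\leq s\leq t$, be the largest number of edges in a graph on $n$ vertices containing no complete bipartite graph ({\em biclique}) $K_{s,t}$. K\H{o}v\'ari, S\'os and Tur\'an \cite{kst} proved in 1954 that
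\begin{equation}\label{KST}
\ex(n,K_{s,t})=O\bigl(n^{2-1/s}\bigr).
\end{equation}
A central conjecture of the subject asserts that \eqref{KST} is always sharp. To our knowledge it is open already for $K_{4,4}$.

Sharpness was established for $s=2$ by Erd\H{o}s, R\'enyi and S\'os \cite{ers} and Brown \cite{brown}, and for $s=3$ by Brown \cite{brown}. The norm graphs of Koll\'ar, R\'onyai and Szab\'o \cite{krs} and of Alon, R\'onyai and Szab\'o \cite{ars} cover the range $t>(s-1)!$. Further constructions for large $t$ were found in \cite{bbk,bukh1}, and Bukh \cite{bukh2} reached $t\geq 9^{s+o(s)}$. All these constructions follow one scheme: the vertices are $\FF_q$-points of varieties of dimension $s$, and adjacency is given by a hypersurface of bounded degree. One is thus led to the following question: {\em how small can $t$ be in this scheme, and can it be equal to $s$ for some $s\geq4$?}

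The closest earlier work is due to Blagojevi\'c, Bukh and Karasev \cite{bbk}. They found a topological obstruction for hypersurfaces in $\mathbb R^s\times\mathbb R^s$, and deduced that the constructions for $K_{2,2}$ and $K_{3,3}$ have no direct analogue for $s\geq 4$. This obstruction does not address equations which vary with the finite field, as those of the norm graphs do. Bukh and Jiang \cite{bj} asked when a hypersurface over a given field is free of $K_{s,t}$, and obtained results for $s\leq2$ over algebraically closed fields. Over finite fields, particular graphs have been examined. For instance, copies of $K_{4,6}$ in the graphs of \cite{ars} were found by Grosu \cite{grosu} and by Bayer, M\'esz\'aros, R\'onyai and Szab\'o \cite{bmrs}.

The difficulty over a finite field is that bicliques can be absent for arithmetic reasons.

\medskip

\noindent{\bf Example.} Brown's graph is given by
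$$(x_1-y_1)^2+(x_2-y_2)^2+(x_3-y_3)^2=1.$$
Over $\FF_p$ with $p\equiv 3 \pmod 4$ it contains no $K_{3,3}$. Over $\FF_{p^2}$, where $-1=i^2$, every point $x=(\sigma,i\sigma,0)$ is adjacent to every point $y=(\tau,i\tau,1)$. So the question cannot be answered by passing to the algebraic closure.

\subsection{Bicliques in algebraic graphs}
We work with the following class of graphs.

\begin{definition}\label{alg}
A bipartite graph is {\em algebraic of complexity at most $D$ over $\FF_q$} if its set of edges is
\begin{equation}\label{edges}
\bigl\{(x,y)\in\FF_q^D\times\FF_q^D:\ P_1(x,y,\zeta)=\dots=P_D(x,y,\zeta)=0\ \text{ for some }\zeta\in\FF_q^D\bigr\},
\end{equation}
where the $P_i$ are polynomials over $\FF_q$ of degree at most $D$. Its vertices are the endpoints of these edges.
\end{definition}

The variables $\zeta$ allow one to remove subvarieties and to impose conditions such as being a square. A non-bipartite graph is treated through its bipartite double cover, which contains $K_{s,t}$ exactly when the graph does. Our main result is as follows.

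\begin{theorem}\label{main}
For all $s\geq4$ and $D\geq1$ there is a number $p_0$ with the following property. Let $G$ be an algebraic graph of complexity at most $D$ over a field $\FF_q$ of characteristic at least $p_0$, and let
\begin{equation}\label{dense}
|V(G)|\leq Dq^s,\qquad |E(G)|\geq q^{2s-1}/D.
\end{equation}
Then $G$ contains $K_{s,t}$ with
$$t=\max\bigl\{s,\ 2^{\lfloor s/16\rfloor}\bigr\}.$$
\end{theorem}

Let $t(s)$ be the least $t\geq s$ for which $K_{s,t}$-free algebraic graphs satisfying \eqref{dense} exist, with $D$ fixed, in arbitrarily large characteristic. Together with \cite{ers,brown}, Theorem \ref{main} gives

\begin{corollary}
For $s\geq2$, the equality $t(s)=s$ holds if and only if $s=2$ or $s=3$. Moreover, $t(s)>2^{\lfloor s/16\rfloor}$ for all $s\geq 2$.
\end{corollary}

In particular, no construction of this kind can replace the range $t\geq9^{s+o(s)}$ of \cite{bukh2} by a subexponential one.

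\begin{remark}
Theorem \ref{main} concerns algebraic graphs only, and gives no new upper bound for $\ex(n,K_{s,t})$. It does not cover fields of a fixed small characteristic, or polynomials whose degree grows with $q$.
\end{remark}

\subsection{Equations independent of the field}
If the same equations are required to work for all large primes, the arithmetic difficulty disappears. A much shorter argument then gives a better constant, for incidence varieties of any codimension.

\begin{theorem}\label{uniform}
Let $s\geq2$, let $P_1,\dots,P_D$ have integer coefficients, and let $G_p$ be the graph \eqref{edges} over $\FF_p$. Suppose that $G_p$ has $n_p\to\infty$ vertices, and that for all large primes $p$ it is $K_{s,t}$-free and has at least $cn_p^{2-1/s}$ edges, where $c>0$. Then $t>2^{s-2}$.
\end{theorem}

Theorem \ref{main} and \cite{ars} show that $5\leq t(4)\leq7$. We leave open

\begin{problem}
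Determine $t(4)$. Is $t(s)>2^{s-2}$ for every $s$?
\end{problem}

\subsection{Overview of the method}
Our starting point is the work of Kossovskiy and Zaitsev \cite{kz}. To classify second order ODEs, they replace an equation by its manifold of solutions, which is a hypersurface in the product of the space of variables and the space of solutions. They study it up to separate changes of coordinates in the two factors, in the way a real hypersurface is studied in CR-geometry \cite{cm}. An algebraic graph is also a hypersurface in a product, and such changes of coordinates merely rename its vertices. We take from \cite{kz} the canonical bilinear form, the identification with a space of $1$-jets, and the resulting parameterizations of the leaves. Only these first steps of their normalization are needed.

In Section 2 we pass to a field of characteristic zero, in the manner of Ax \cite{ax}. In Section 3 we show that in the absence of bicliques the hypersurface is indeed a manifold of solutions. The neighborhood of each vertex is then locally a projective space, and the common neighbors of several vertices form a projective variety $\Sigma$. Linear sections of $\Sigma$ produce bicliques, while a count of parameters shows that $\Sigma$ contains no arc of small linear span. In Section 4 we deduce that the quadratic model of $\Sigma$ has exponentially large degree. A theorem of Cohen and Moshkovitz \cite{como} on tensors keeps this argument within the ground field. In Section 5 we find $K_{4,4}$ near a node of a curve of common neighbors, and complete the proofs.

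\section{Incidence manifolds}

Let $F$ be a field of characteristic zero. An extension $K/F$ is {\em regular} if $F$ is algebraically closed in $K$. A regular extension of a regular extension is regular. The function field of a geometrically irreducible variety over $K$ and the fraction field of $K[[\tau_1,\dots,\tau_n]]$ are regular over $K$. In what follows $K$ is always a regular extension of $F$, and to {\em enlarge} $K$ means to replace it by a regular extension.

\begin{definition}
An {\em incidence manifold of order $s$} over $F$ consists of smooth geometrically irreducible varieties $X,Y,\M,\V$ and a smooth morphism $\V\to\M$. Here $\dim X=\dim Y=s$, and $\M\subset X\times Y$ is a locally closed hypersurface whose projections to $X$ and $Y$ are smooth.

An {\em edge} over $K$ is a point $(x,y)\in\M(K)$ which lifts to $\V(K)$. We then call $x$ and $y$ {\em neighbors}. We say that $\M$ {\em contains} $K_{s,t}$ if, for some regular extension $K/F$, the graph formed by the edges over $K$ does. The part of size $s$ may lie in either $X$ or $Y$.
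\end{definition}

Edges exist, since the generic point of $\V$ gives one. When looking for bicliques we may replace the four varieties by dense open subsets. As $\V\to\M$ is smooth,
\begin{equation}\label{persist}
\text{\em a $K[[\tau_1,\dots,\tau_n]]$-point of $\M$ is an edge if its value at $\tau=0$ is an edge.}
\end{equation}
We use \eqref{persist} throughout. In particular, suppose that $\M$ contains a product of two smooth formal germs of positive dimension through an edge. Then it contains every biclique, because each germ has infinitely many $K[[\eps]]$-points.

\begin{proposition}\label{reduction}
Suppose that every incidence manifold of order $s\geq 2$ contains $K_{s,t}$. Then, for each $D$, every algebraic graph of complexity at most $D$ satisfying \eqref{dense} contains $K_{s,t}$, provided the characteristic is large enough.
\end{proposition}

\begin{proof}
Take a sequence of counterexamples over fields $\FF_{q_n}$ whose characteristics tend to infinity, and let $F$ be a nonprincipal ultraproduct of these fields. It has characteristic zero. By the Lang--Weil estimate \cite{lw}, the $F$-points of a geometrically irreducible variety over $F$ are Zariski dense.

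The polynomials in \eqref{edges} define an algebraic set $\V_0$ over $F$, and by \L o\'s's theorem the graph given by $\V_0(F)$ is $K_{s,t}$-free. The same holds for $\V_0(K)$ whenever $K/F$ is regular. Indeed, the vertices of a biclique over $K$, together with the witnesses $\zeta$ of its edges, form the generic point of a geometrically irreducible variety over $F$. A general $F$-point of this variety would be a biclique over $F$.

The components of the Zariski closure of $\V_0(F)$ have dense sets of $F$-points, so they are geometrically irreducible. For almost all $n$, the corresponding varieties over $\FF_{q_n}$ account for all the edges. If a projection of one of them has dimension $d$, then the projection of its set of $\FF_{q_n}$-points has cardinality of exact order $q_n^d$. This follows from the Lang--Weil estimate for an open subset on which the fibers have constant dimension. By \eqref{dense}, there is therefore a component $\V$ such that the closures $\M,X,Y$ of its projections to the variables $(x,y)$, $x$, $y$ satisfy
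$$\dim\M\geq2s-1,\qquad \dim X\leq s,\qquad \dim Y\leq s.$$
After passing to open subsets, these varieties and the maps between them are smooth. If $\M$ is open in $X\times Y$, then \eqref{persist} gives every biclique. Otherwise we have an incidence manifold of order $s$, which contains $K_{s,t}$ by assumption. Both cases are contradictory.
\end{proof}

We need two facts about regular extensions.

\begin{lemma}\label{algebraic}
Suppose that $\M$ contains no $K_{s,t}$. If $x$ is a common neighbor of distinct vertices $y_1,\dots,y_s$, then $x$ is algebraic over $F(y_1,\dots,y_s)$. The same holds with $X$ and $Y$ interchanged.
\end{lemma}

\begin{proof}
Let $L$ be the algebraic closure of $F(y_1,\dots,y_s)$ in $K$. Since $K/L$ is regular, the tensor product of $t$ copies of $K$ over $L$ is a domain whose fraction field is regular over $L$, and hence over $F$. If $x$ is not defined over $L$, its $t$ copies are distinct common neighbors of $y_1,\dots,y_s$.
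\end{proof}

\begin{lemma}\label{split}
Let $W\subset\Af^n$ be a geometrically irreducible variety over $K$ of dimension $e\geq1$ and degree $d$. After enlarging $K$, there are $e$ affine hyperplanes whose intersection meets $W$ transversally in $d$ distinct smooth $K$-points.
\end{lemma}

\begin{proof}
By Bertini's theorem we may assume that $e=1$. In characteristic zero, the monodromy group of a general hyperplane section of an irreducible curve is the full symmetric group \cite[Ch.~III, \S1]{acgh}. So the variety of transversal hyperplanes with an ordering of their $d$ intersection points is geometrically irreducible. Take its generic point.
\end{proof}

\section{Canonical projective structures}

In this section and the next, $\M$ is an incidence manifold of order $s\geq2$ which {\em contains no $K_{s,t}$}. We write $f(x,y)=0$ for a local equation of $\M$. The fibers of the two projections are denoted by $H_x\subset Y$ and $H_y\subset X$. They are the leaves of two foliations of $\M$.

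Let $T',T''\subset T\M$ be the tangent bundles of these foliations. Then $T'\oplus T''$ is the kernel of the form $\theta=d_xf|_\M$. Since $T'$ and $T''$ are integrable, $d\theta$ vanishes on each of them. It therefore reduces to a pairing
\begin{equation}\label{levi}
T_xH_y\times T_yH_x\longrightarrow K,
\end{equation}
given up to sign by the matrix $f_{xy}$. This is the canonical bilinear form of \cite{kz}, the analogue of the Levi form. The next proof is the construction of the Levi foliation, cf.\ Freeman \cite{freeman}.

\begin{proposition}\label{nondeg}
The pairing \eqref{levi} is nondegenerate on a dense open subset of $\M$.
\end{proposition}

\begin{proof}
Shrink $\M$ so that the pairing has constant corank $r$, and suppose that $r>0$. Its two kernels $N'\subset T'$ and $N''\subset T''$ have rank $r$. Their sum is the Cauchy characteristic distribution of $\ker\theta$, so it is integrable. Let $\Lambda$ be its formal leaf through an edge. Then $\dim\Lambda=2r$, and the projections of $\Lambda$ to $X$ and $Y$ have constant rank $r$. Their images are smooth germs $\Lambda_X,\Lambda_Y$ of dimension $r$. Comparing dimensions, we get $\Lambda=\Lambda_X\times\Lambda_Y$. Thus $\M$ contains every biclique, a contradiction.
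\end{proof}

We replace $\M$ by this open subset. The differential of the map
$$\chi_x\colon H_x\to\PP T_x^*X\cong\PP^{s-1},\qquad y\mapsto[d_xf(x,y)]$$
is the pairing \eqref{levi}. The same is true with $X$ and $Y$ interchanged. Hence
\begin{equation}\label{etale}
\text{\em the natural maps $\M\to\PP T^*X$ and $\M\to\PP T^*Y$ are \'etale.}
\end{equation}
The map $\chi_x$ is the {\em canonical projective structure} on $H_x$. Its hyperplanes are the sets $\{y:\ d_xf(x,y)v=0\}$ with $0\neq v\in T_xX$.

Property \eqref{etale} also provides normalized coordinates. At an edge $(x,y)$, take any formal coordinates $(z,w)=(z_1,\dots,z_{s-1},w)$ on $Y$, centered at $y$, in which $H_x=\{w=0\}$. The nearby leaves are graphs over $z$. By \eqref{etale}, the gradient $a$ and the value $b$ of the graphing function at $z=0$ are formal coordinates on $X$. In them,
\begin{equation}\label{normal}
\M=\bigl\{w=b+\langle a,z\rangle+R(z,a,b)\bigr\},\qquad R=O(|z|^2),\quad R(z,0,0)=0 .
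\end{equation}
Thus a leaf is determined by its $1$-jet, and $\M$ is the manifold of solutions of a complete system of second order equations for $w(z)$.

We now give two properties of the projective structures. The first says that hyperplanes can be used in place of vertices.

\begin{proposition}\label{hyper}
Let $x_0,\dots,x_j$ be distinct vertices, and let $v_1,\dots,v_e\in T_{x_0}X$, where $j+1+e=s$. Suppose that $d$ distinct common neighbors of $x_0,\dots,x_j$ are simple solutions of the system
\begin{equation}\label{system}
f(x_i,y)=0\quad(0\leq i\leq j),\qquad d_xf(x_0,y)v_l=0\quad(1\leq l\leq e).
\end{equation}
Then $d<t$.
\end{proposition}

\begin{proof}
We may assume that $d\geq1$, so that the $v_l$ are linearly independent. In formal coordinates at $x_0$, put $x'_l=x_0+\delta v_l\in X(K[[\delta]])$. The $s$ vertices $x_i,x'_l$ are distinct. The equations
$$f(x_i,y)=0,\qquad \delta^{-1}\bigl(f(x'_l,y)-f(x_0,y)\bigr)=0$$
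become \eqref{system} at $\delta=0$. By Hensel's lemma, each of the $d$ solutions lifts to $K[[\delta]]$. By \eqref{persist}, the lifts are neighbors of all $s$ vertices.
\end{proof}

The second property says that an arc of common neighbors has a large linear span.

\begin{proposition}\label{span}
Let $(x_0,\dots,x_j)$ be a generic point of $X^{j+1}$ over $F$. Let $y(\tau)\in Y(K[[\tau]])$ be a nonconstant arc which lies in all the $H_{x_i}$ and starts at a common neighbor of the $x_i$. If $\chi_{x_0}(y(\tau))$ lies in a projective subspace of dimension $h-1$ defined over $K$, then
\begin{equation}\label{count}
(s-h)^2\leq s(s-j-2).
\end{equation}
\end{proposition}

\begin{proof}
Put $y_l=y(\tau_l)$, where $\tau_1,\dots,\tau_s$ are independent variables. These are distinct common neighbors of the $x_i$, and they generate a field of transcendence degree at least $s$ over $K$. So the transcendence degree $\rho$ of $F(x_0,\dots,x_j,y_1,\dots,y_s)$ over $F$ satisfies
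$$\rho\geq(j+1)s+s.$$
On the other hand, each $x_i$ is algebraic over $F(y_1,\dots,y_s)$ by Lemma \ref{algebraic}. By \eqref{etale}, each $y_l$ is algebraic over the field generated by $x_0$ and $\chi_{x_0}(y_l)$. The $s\times s$ matrices of rank at most $h$ form a variety of dimension $s^2-(s-h)^2$, and the corresponding variety of $s$-tuples in $\PP^{s-1}$ has dimension smaller by $s$. Adding the $s$ parameters of $x_0$, we obtain
$$\rho\leq s^2-(s-h)^2.$$
The two estimates give \eqref{count}.
\end{proof}

\section{The quadratic model of a common neighborhood}

Assume that $s\geq16$, and put
$$e=\lfloor 3s/8\rfloor,\qquad j=s-1-e.$$
The fiber product of $j+1$ copies of $\M$ over $Y$ is smooth. Consider its formal germ at the diagonal point given by an edge, and let $(x_0,\dots,x_j,y)$ be the generic point of this germ. After enlarging $K$, all the pairs $(x_i,y)$ are edges over $K$, and the tuple is a generic point over $F$ of a component of the fiber product.

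By \eqref{etale}, the covectors $d_yf(x_i,y)$ are linearly independent. Hence the projection to $X^{j+1}$ is smooth at our point, and $(x_0,\dots,x_j)$ is generic in $X^{j+1}$. Moreover, $y$ is the generic point of an $e$-dimensional variety
$$\Sigma\subset H_{x_0}\cap\dots\cap H_{x_j}$$
over the field $L=F(x_0,\dots,x_j)$. After shrinking $\Sigma$, the map $\chi_{x_0}$ immerses it into $\PP^{s-1}$.

Write $\phi=d_xf(x_0,\cdot)|_\Sigma$. The tangent hyperplanes of $\Sigma$ at $y$ form the $j$-dimensional space
$$\mathcal N_y=\bigl\{v\in T_{x_0}X:\ \langle\phi,v\rangle\text{ vanishes to order at least $2$ at }y\bigr\}.$$
The Hessians of the functions $\langle\phi,v\rangle$ define the second fundamental form
$$S\colon\ \mathcal N_y\times T_y\Sigma\times T_y\Sigma\longrightarrow L(y),$$
a trilinear form over the field $L(y)$.

We recall two invariants of a trilinear form. Its {\em slice rank} $\SR$ is the least sum of the codimensions of three subspaces, defined over the ground field, on whose product the form vanishes. Its {\em geometric rank} $\GR$ is the codimension, over the algebraic closure, of the set of pairs $(u,u')$ with $S(\cdot,u,u')=0$. Cohen and Moshkovitz \cite[Theorem 1]{como} proved that every trilinear form over a perfect field satisfies
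\begin{equation}\label{ranks}
\SR\leq3\GR .
\end{equation}
The next proof adapts the classical argument showing that the contact locus of a general tangent hyperplane is linear; see, e.g., \cite{gh}.

\begin{proposition}\label{slice}
The form $S$ has slice rank at least $e$.
\end{proposition}

\begin{proof}
Suppose not. Then there are integers $c,r$ with $c+r<e$ and a subspace $\mathcal A_y\subset\mathcal N_y$ of codimension $c$, defined over $L(y)$, such that the Hessian of every $v\in\mathcal A_y$ has rank at most $r$. This bound persists under extension of the field. After shrinking $\Sigma$, the two spaces extend to vector bundles over it, with total spaces
$$\mathcal A\subset\mathcal N\subset\Sigma\times T_{x_0}X,\qquad \dim\mathcal A=e+j-c=s-1-c.$$
Let $\pi\colon\mathcal A\to T_{x_0}X$ be the projection. Enlarge $K$ by adjoining a generic vector $v\in\mathcal A_y$. Then $(y,v)$ is a generic point of $\mathcal A$ over $L$. Near this point, $\pi$ is therefore a smooth map to a smooth open part of the closure of its image. Let $\Sigma_v\subset\Sigma$ be the formal germ at $y$ of the fiber of $\pi$ over $v$. It is smooth and defined over $K$. Put $g=\dim\Sigma_v$.

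A vector $(\dot y,0)$ is tangent to $\mathcal N$ at $(y,v)$ exactly when $\dot y$ lies in the kernel of the Hessian of $v$. Tangency to $\mathcal A$ imposes at most $c$ further linear conditions. Hence
$$g\geq e-r-c\geq1.$$

Let $T$ be the tangent space at $v$ to the image of $\pi$. It has dimension $s-1-c-g$, and it is the image of $d\pi$ at every point of the fiber $\Sigma_v$. Differentiate the identity $\langle\phi,v\rangle=0$ on $\mathcal A$ along a tangent vector $(\dot y,\dot v)$. Since $\langle d\phi(\dot y),v\rangle=0$ on $\mathcal N$, we get $\langle\phi,\dot v\rangle=0$. Thus $\phi(\Sigma_v)$ lies in the annihilator of $T$, which has dimension $c+g+1$.

Cut $\Sigma_v$ transversally by $g-1$ hyperplanes through $y$. This gives a nonconstant arc to which Proposition \ref{span} applies with $h=c+2\leq e+1$. Consequently $(s-e-1)^2\leq s(e-1)$. But
$$(s-e-1)^2-s(e-1)\geq\Bigl(\frac{5s}8-1\Bigr)^2-s\Bigl(\frac{3s}8-1\Bigr)=\Bigl(\frac s8-1\Bigr)^2>0,$$
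a contradiction.
\end{proof}

We can now prove the main result of this section.

\begin{proposition}\label{exponential}
If an incidence manifold of order $s\geq16$ contains no $K_{s,t}$, then $t>2^{\lfloor s/16\rfloor}$.
\end{proposition}

\begin{proof}
Choose affine coordinates $(u,u')\in\Af^e\times\Af^j$ in $\PP^{s-1}$ in which the germ of $\Sigma$ at $y$ is
$$u'=Q(u)+O(|u|^3).$$
The quadratic map $Q$ represents $S$. With the weights $[u]=1$, $[u']=2$, this germ has the homogeneous model
$$W=\bigl\{u'=Q(u)\bigr\}.$$

Let $\kappa$ be the codimension of the cone $B=\{Q=0\}\subset\Af^e$ over the algebraic closure. If $u$ is a smooth point of $B$ and $\dot u\in T_uB$, then $S(\cdot,u,\dot u)=0$. These pairs form a set of dimension $2(e-\kappa)$, so $\GR(S)\leq2\kappa$. Proposition \ref{slice} and \eqref{ranks} give $e\leq6\kappa$, whence
$$\kappa\geq\lfloor s/16\rfloor.$$

A general linear subspace of dimension $\kappa$ meets $B$ only at the origin. On this subspace, $\kappa$ general linear combinations of the components of $Q$ have no nontrivial common zero. They define a finite map $\Af^\kappa\to\Af^\kappa$ of degree $2^\kappa$. A general fiber of this map is a section of $W$ by an affine subspace of codimension $e$. Hence $d=\deg W\geq2^\kappa$.

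By Lemma \ref{split}, after enlarging $K$ there are affine functions $\ell_1,\dots,\ell_e$ with $d$ simple common zeros in $W(K)$. In the coordinates $U=u/\eps$, $U'=u'/\eps^2$, the equation of $\Sigma$ becomes $U'=Q(U)+O(\eps)$, with right-hand side in $K[U][[\eps]]^j$. By Hensel's lemma, the hyperplanes $\ell_l(U,U')=0$ meet $\Sigma$ transversally in $d$ distinct points over $K((\eps))$. These points reduce to $y$ at $\eps=0$, so they are common neighbors of $x_0,\dots,x_j$. Proposition \ref{hyper} gives $t>d$.
\end{proof}

\section{Existence of a balanced biclique}

It remains to find $K_{s,s}$ for every $s\geq4$. We first treat $s=4$, in three steps, and then argue by induction. In Steps 1--3, $\M$ is an incidence manifold of order $4$ containing no $K_{4,4}$, so that Section 3 applies with $s=t=4$. We derive a contradiction.

\smallskip

\noindent{\bf 1. Construction of a node.}
In the fiber product of four copies of $\M$ over $Y$, let $\mathcal R$ be the set of tuples $(x_0,\dots,x_3,y)$ for which the points $[d_yf(x_i,y)]\in\PP T_y^*Y$ are distinct and collinear. By \eqref{etale}, $\mathcal R$ is smooth, and it is defined as a scheme by the $3\times3$ minors of the matrix $M$ with rows $d_yf(x_i,y)$.

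We can choose a generic point over $F$ of a component of $\mathcal R$ so that all four pairs $(x_i,y)$ are edges. To do so, take a generic edge $(x,y)$, put $p=d_yf(x,y)$, and take a generic covector $p'$ at $y$. Then lift the four points $[p+\tau_ip']$ to $\M(K[[\tau_0,\dots,\tau_3]])$ by \eqref{etale}, and enlarge $K$.

Let $E\subset T_yY$ be the two-dimensional kernel of $M$. The relations $c=(c_0,\dots,c_3)$ among the rows of $M$ also form a two-dimensional space. Each of them gives a symmetric bilinear form on $E$,
$$Q_c=\sum_i c_i\,f_{yy}(x_i,y)\big|_{E}.$$
These forms have no common kernel. Indeed, the tangent space to the matrices of rank two at $M$ consists of the $\dot M$ with $c\dot Mv'=0$ for all relations $c$ and all $v'\in E$. So a nonzero vector $v$ in the common kernel gives a tangent vector $(0,0,0,0,v)$ to $\mathcal R$. As our point is generic, this is a nonzero derivation of $F(x_0,\dots,x_3,y)$ over $F(x_0,\dots,x_3)$. That is impossible by Lemma \ref{algebraic}.

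A linear space of degenerate binary quadratic forms has a common kernel. Hence the discriminant of $Q_c$ is a nonzero quadratic form in $c$. The four relations which omit one row are pairwise non-proportional, because any two rows are independent. At least one of them therefore gives a nondegenerate form. After renumbering, it is the relation omitting $x_3$. This means that on the smooth surface germ $\Sigma=H_{x_0}\cap H_{x_1}$ at $y$,
\begin{equation}\label{node}
f(x_2,\cdot)|_\Sigma=Q(u)+O(|u|^3),\qquad u=(u_1,u_2),
\end{equation}
with $Q$ nondegenerate. Thus $H_{x_0}\cap H_{x_1}\cap H_{x_2}$ has a node at $y$, and $H_{x_3}$ is tangent to both of its branches.

\smallskip

\noindent{\bf 2. Branches defined over the ground field.}
Suppose that $Q$ factors over $K$. Then both branches are smooth formal curves over $K$. Neither lies in $H_{x_3}$, since otherwise $x_0,\dots,x_3$ would have infinitely many common neighbors.

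Take coordinates \eqref{normal} at the edge $(x_3,y)$ in which the branches are tangent to the $z_1$- and $z_2$-axes. On them we have, respectively,
$$w=-A_1z_1^{d_1}+\cdots,\qquad w=-A_2z_2^{d_2}+\cdots,\qquad A_i\neq0,\quad d_i\geq2.$$
We move $x_3$ to the vertex with coordinates $(a_1,a_2,0,b)$. Its neighbors on the $i$-th branch are given by
\begin{equation}\label{branch}
b+a_iz_i+A_iz_i^{d_i}+O\bigl(z_i^{d_i+1}\bigr)+z_i^2\,O(a_1,a_2,b)=0.
\end{equation}

For an indeterminate $\alpha$ and $A\neq0$, the splitting field of
\begin{equation}\label{trinomial}
1+\alpha U+AU^d
\end{equation}
over $K(\alpha)$ is regular over $K$. Indeed, the finite branch points of $\alpha=-(1+AU^d)/U$ come from the roots of $(d-1)AU^d=1$. These are simple critical points with distinct critical values $-d/((d-1)U)$. The geometric monodromy group is thus transitive and generated by transpositions, so it is the full symmetric group. Enlarging $K$ twice, we find $\alpha_1,\alpha_2\in K$ such that $1+\alpha_iU+A_iU^{d_i}$ has $d_i$ simple roots in $K$ for $i=1,2$. All these roots are nonzero.

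If $d_1,d_2\leq3$, put
$$b=\eps^{d_1d_2},\qquad a_1=\alpha_1\eps^{(d_1-1)d_2},\qquad a_2=\alpha_2\eps^{d_1(d_2-1)}.$$
Substitute $z_1=\eps^{d_2}U$ on the first branch and $z_2=\eps^{d_1}U$ on the second. Since $d_1<2d_2$ and $d_2<2d_1$, equation \eqref{branch} divided by $\eps^{d_1d_2}$ becomes
$$1+\alpha_iU+A_iU^{d_i}+O(\eps)=0.$$
Hensel's lemma gives $d_1+d_2\geq4$ distinct common neighbors of $x_0,x_1,x_2$ and the moved vertex.

If, say, $d_1\geq4$, we make the same choice of $b$ and $a_1$, put $a_2=0$, and use only the first branch. This gives $d_1$ common neighbors. In both cases $\M$ contains $K_{4,4}$, a contradiction.

\smallskip

\noindent{\bf 3. Conjugate branches.}
Suppose now that $Q$ does not factor over $K$. This remains true when $K$ is enlarged. Here we discard $x_3$ and smooth the node by moving $x_2$.

Take affine coordinates $(u_1,u_2,u_3)$ for the projective structure of $H_{x_0}$, centered at $y$, in which $\Sigma$ is a graph $u_3=\psi(u_1,u_2)$. Adjoin a generic vector $v\in T_{x_2}X$ to $K$, and put $x_2'=x_2+\eps^2v$ in \'etale coordinates on $X$. The triple $(x_0,x_1,y)$ is generic in a component of $\M\times_Y\M$, so $(x_0,x_1)$ is generic in $X^2$, as in Section 4. Hence $(x_0,x_1,x_2')$ is generic in $X^3$ over $F$.

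Put $(u_1,u_2)=\eps U$. By \eqref{node}, the curve $\Sigma\cap H_{x_2'}$ has the equation
$$q_\eps(U)=Q(U)+c+O(\eps)=0,\qquad q_\eps\in K[U][[\eps]],$$
where $c=d_xf(x_2,y)v\neq0$. Its model is the smooth conic $C=\{Q+c=0\}$. Enlarge $K$ so that $C$ has a $K$-point. A local parameterization of $C$ at this point lifts by Hensel's lemma to a nonconstant arc in $\{q_\eps=0\}$. By Proposition \ref{span} with $s=4$ and $j=2$, {\em this arc lies in no plane of $\PP^3$ over $K((\eps))$}.

We now find a model of the curve which is still not planar. Put $g_0=\psi(\eps U)\in K[U][[\eps]]$. If $g_n|_{\eps=0}$ agrees on $C$ with an affine function $\ell_n(U)$, define $g_{n+1}\in K[U][[\eps]]$ by
$$g_n=\ell_n+h_nq_\eps+\eps g_{n+1},$$
with a suitable $h_n\in K[U]$. If this process continued forever, the curve would lie in the plane $u_3=\sum\eps^n\ell_n(U)$. So it stops at some $n$, and the polynomial $g=g_n|_{\eps=0}$ does not agree with an affine function on $C$. Modulo $q_\eps$ we have
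\begin{equation}\label{affine}
g_n=\eps^{-n}\Bigl(u_3-\sum_{i<n}\eps^i\ell_i(U)\Bigr),
\end{equation}
which is an affine function of $u_1,u_2,u_3$ over $K((\eps))$.

Let $W\subset\Af^3$ be the graph of $g$ over $C$. It is a geometrically irreducible curve which is not planar, so $\deg W\geq3$. Its degree is the number of poles, counted with multiplicity, of a general linear combination of $U_1,U_2,g$ on the projective closure of $C$. These poles lie at the two points at infinity of $C$. The two points are conjugate over $K$, so the two pole orders are equal. Hence $\deg W$ is {\em even}, and
$$\deg W\geq4.$$

By Lemma \ref{split}, after enlarging $K$ some plane $\ell=0$ meets $W$ transversally in at least four $K$-points. They lift to simple solutions of $q_\eps=\ell(U,g_n)=0$. By \eqref{affine} and \eqref{persist}, we obtain four common neighbors of $x_0,x_1,x_2'$ at which a hyperplane of $H_{x_0}$ meets the curve transversally. This contradicts Proposition \ref{hyper}.

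We have shown that every incidence manifold of order $4$ contains $K_{4,4}$.

\smallskip

\noindent{\bf 4. Reduction of the order.}
Let $\M$ have order $s\geq5$ and contain no $K_{s,s}$. Fix an edge $(x_0,y_0)$ over $K$, and put
$$X'=H_{y_0}\setminus\{x_0\},\qquad Y'=H_{x_0}\setminus\{y_0\},\qquad \M'=\M\cap(X'\times Y').$$
In the coordinates \eqref{normal} we have $H_{y_0}=\{b=0\}$ and $H_{x_0}=\{w=0\}$. So $\M'$ is given by
$$\langle a,z\rangle+O\bigl(|z|^2|a|\bigr)=0.$$
By Hensel's lemma, it has a point with
$$z=\eps(1,0,\dots,0)+O(\eps^2),\qquad a=\eps(0,1,0,\dots,0)+O(\eps^2).$$
At this point $\M'$ is a hypersurface, smooth over $X'$ and over $Y'$.

Let $\V'\to\M'$ parameterize lifts to $\V$ of the three pairs $(x,y)$, $(x,y_0)$, $(x_0,y)$. This morphism is smooth, and our point lifts to $\V'$ by \eqref{persist}. Pass to smooth irreducible neighborhoods of these points. They are geometrically irreducible, as they have smooth rational points. We get an incidence manifold of order $s-1$ over $K((\eps))$. It contains no $K_{s-1,s-1}$, since adding $x_0$ and $y_0$ would give $K_{s,s}$ in $\M$.

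By induction on $s$, Steps 1--4 prove

\begin{proposition}\label{balanced}
Every incidence manifold of order $s\geq4$ contains $K_{s,s}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{exponential} and \ref{balanced}, every incidence manifold of order $s\geq4$ contains $K_{s,t}$ with $t=\max\{s,2^{\lfloor s/16\rfloor}\}$. Now apply Proposition \ref{reduction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
The graph defined by the $P_i$ over $\CC$ is $K_{s,t}$-free. Otherwise there would be a copy of $K_{s,t}$ over a number field, and hence in $G_p$ for all large primes splitting completely in that field.

Let $N\geq1$ be the dimension of the set of complex vertices. Apply the Lang--Weil estimate at primes which split completely in a field of definition of all components of $\{P_1=\dots=P_D=0\}$. It shows that the set of complex edges has dimension at least $(2-1/s)N$. So this set contains a smooth variety $\M$ of at least that dimension, which projects submersively onto smooth varieties $X,Y$ of dimensions at most $N$. These dimensions are positive, and the codimension $d$ of $\M$ in $X\times Y$ satisfies
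$$ds\leq\min\{\dim X,\dim Y\}.$$
Also $d\geq1$, since an open subset of $X\times Y$ contains every biclique.

Fix an edge $(x,y)\in\M$ and a subspace $E\subset T_yH_x$ of dimension $s-2$. The conditions $y\in H_{x'}$ and $E\subset T_yH_{x'}$ amount to $d(s-1)<\dim X$ equations on $x'$, and they hold at $x'=x$. They therefore have $s$ distinct solutions $x_1,\dots,x_s$. The point $y$ is an isolated solution of the $ds$ equations of $H_{x_1}\cap\dots\cap H_{x_s}$, because the graph is $K_{s,t}$-free. Hence $\dim Y=ds$. The Jacobian matrix of these equations annihilates $E$, so $s-2$ independent linear combinations of them vanish to order at least two at $y$. The solution thus has multiplicity at least $2^{s-2}$.

This multiplicity is the local degree of the projection from the $s$-fold fiber product of $\M$ over $Y$ to $X^s$. Both are complex manifolds of the same dimension. A general nearby $s$-tuple of vertices therefore has at least $2^{s-2}$ distinct common neighbors, and $t>2^{s-2}$.
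\end{proof}

\end{document}
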